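# A body pulled through an ideal gas: Drift, diffusion and the Einstein relation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study a disk of arbitrary mass which slides along its axis under a constant force and collides elastically with an infinite ideal gas in $\mathbb R^d$, $d\ge3$. The gas starts in thermal equilibrium, with no cutoff on the velocities, and the evolution is deterministic. We show that the polynomial rate at which the gas is renewed around the axis passes to the gas seen from the disk, at the price of essentially one power of time. This gives convergence to a nonequilibrium steady state for every force.

It follows that the disk has a terminal velocity with the sign of the force, and that its fluctuations converge to a nondegenerate Brownian motion. Velocity and variance are continuous in the force and satisfy the Einstein relation. Mass, density and temperature are fixed throughout.

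*MSC:* Primary 82C05; secondary 60F17, 60K37.

*Keywords:* Rayleigh gas, environment process, transference principle, central limit theorem, Einstein relation.

## 1. Introduction

A body pulled through a gas by a constant force $F$ is expected to reach a terminal velocity $v(F)$ and to diffuse around its mean motion, with a variance $\sigma^2(F)$ per unit time. The two should be linked by the Einstein relation $v'(0)=\beta\sigma^2(0)/2$, where $\beta$ is the inverse temperature. Deriving these facts from Newton's equations is a classical problem of nonequilibrium statistical mechanics [Spohn (1991), Lebowitz and Rost (1994)]. It is difficult even for an ideal gas. The body meets the same particles repeatedly, so its velocity is not Markovian, and for $F\ne0$ no stationary measure is known in advance.

Most results simplify the dynamics by a limit, either of infinite mass ratio [Holley (1971), Dürr, Goldstein and Lebowitz (1981)] or of low density [Bodineau, Gallagher and Saint-Raymond (2016), Fougères (2026)]. Caprino, Marchioro and Pulvirenti (2006) consider a disk sliding along its axis in the mean-field limit, and show that recollisions make the approach to the terminal velocity polynomially slow. At fixed parameters there are results with a thermostat [Chernov et al. (1993)] and for nonthermal media, in which the particles have finitely many velocities or start at rest [Calderoni and Dürr (1989), Pellegrinotti, Sidoravicius and Vares (2000)].

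The closest work is that of Boldrighini and Soloveitchik (1995, 1997), who obtain drift, diffusion and the Einstein relation for a rod sliding through a planar gas. Their gas is Maxwellian only in the direction of motion. The transverse speeds are bounded away from zero, so each particle leaves the track of the rod within a bounded time. A gas in thermal equilibrium contains arbitrarily slow particles, and the memory then has infinite range. To our knowledge, the driven problem for such a gas has remained open.

In this paper we solve it for the sliding disk in every dimension $d\ge3$, for all values of mass, radius, density, temperature and force. We prove convergence to a steady state, a strong law of large numbers, an invariance principle and the Einstein relation.

The guiding idea is the transference principle of Redig and Völlering (2013) for random walks in dynamic random environments. They confine the walker to a cone, so that polynomial mixing of the environment survives up to a volume factor. This gives a positive chance of a coupling that lasts forever, and after a failure they recenter at the walker and make a new attempt. We apply this scheme to couple the disk with a fixed reference system. Three things have to be added. The disk has no speed limit, so the cone must come from the conservation laws. It has no noise of its own, so it must be steered by the gas. Finally, $d=3$ is exactly the case in which their integrability condition fails. There we show that a single slow particle, however long it stays, cannot change the drift.

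The model is set up in Section 2. Section 3 contains the main result, Theorem 3.1, and derives the limit theorems from it. Section 4 verifies our assumption for the ideal gas. The remaining proofs are in Section 5.

## 2. The model

### 2.1. Environment

The disk can only meet particles inside the infinite cylinder that it spans, and a collision changes only the axial velocity of a particle. Hence the times at which a particle enters and leaves the cylinder do not depend on the disk. We call them its birth and its death, and keep only the axial coordinate. As checked in Section 4, this leads to the following description.

A *particle* is a point $z=(s,\ell,x,u)\in\mathbb R\times(0,\infty)\times\mathbb R^2$. It is *alive* during $[s,s+\ell)$, and its *free trajectory* is $x_z(t)=x+u(t-s)$. The *environment* $\omega$ is a Poisson process of particles with intensity
$$\mu(dz)=ds\,\kappa(d\ell)\,dx\,\varphi(u)\,du,\qquad \varphi(u)=\sqrt{\beta/2\pi}\;e^{-\beta u^2/2},$$
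where $\kappa$ is a finite measure. Its law is invariant under shifts of time and space.

### 2.2. The body

The body has mass $M>0$, position $X_t\in\mathbb R$ and velocity $V_t$. The particles have mass 1. We take $X_0=0$, and $V_0$ centered Gaussian with variance $1/(\beta M)$, independent of $\omega$. The joint law is $\mathbb P$.

Between collisions $M\dot V_t=F$. Each particle follows its free trajectory until it first meets the body while alive, and particles do not interact with each other. When the body meets a living particle of current velocity $u$, the velocities become
$$V'=V+\frac{2}{M+1}(u-V),\qquad u'=u-\frac{2M}{M+1}(u-V).\tag{2.1}$$
Velocities are taken right-continuous. A particle stays on one side of the body during its life. Therefore *its velocity is monotone in time*: it increases on the right of the body and decreases on the left.

We call a motion *regular* if its collisions do not accumulate, involve one particle at a time, have nonzero relative velocity, and avoid the births and deaths of the colliding particles as well as integer times. Proposition 5.1 shows that almost surely there is a unique regular motion.

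### 2.3. Environment process

The *environment process* $\eta_t$ consists of $V_t$ and the configuration of living particles, each recorded by its position relative to $X_t$ and its current velocity. Its paths are right-continuous for the vague topology. Unlike the environment, it is affected by the body.

## 3. Ergodicity of the environment process

### 3.1. Assumption on the environment

The following assumption is in force from now on.

**Assumption 1.** The measure $\kappa$ charges every open subinterval of $(0,\infty)$, and $\kappa(t,\infty)\le Ct^{-\gamma}$ for some $\gamma\ge3$.

For the ideal gas in $\mathbb R^d$ it holds with $\gamma=d$.

*Remark.* Couple two environments by giving them the same particles born after time 0. At time $t$ the density of discrepancies is $O(t^{1-\gamma})$. For motion on a line, the condition of Redig and Völlering (2013) asks that $t$ times this quantity be integrable, which means $\gamma>3$.

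### 3.2. Statement of the main theorem

The theorem says that the system, seen from the body, returns repeatedly to one fixed law.

**Theorem 3.1.** *Fix $F_0>0$. There are a constant $K$, a law $\mathbb P^\circ$ of the initial data and, after adding independent randomization, integer random times $0<\tau_1<\tau_2<\cdots$, almost surely finite under $\mathbb P$ and $\mathbb P^\circ$, such that the following holds uniformly in $|F|\le F_0$.*

(a) *The evolution seen from $(\tau_k,X_{\tau_k})$, together with the times $\tau_{k+j}-\tau_k$, is distributed as under $\mathbb P^\circ$. It is independent of $(\tau_j,X_{\tau_j})_{j\le k}$. Moreover $\int_0^{\tau_1}|V_t|\,dt\le K\tau_1$. Under $\mathbb P^\circ$ the law of $\tau_1$ is aperiodic, and $\operatorname{Var}(X_{\tau_1}-c\tau_1)\ge1/12$ for all $c\in\mathbb R$.*

(b) *For $0<q<\gamma-2$,*
$$\mathbb E^\circ\tau_1^{\,q+1}+\mathbb E\,\tau_1^{\,q}\le C_q.$$

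(c) *With $v=v(F):=\mathbb E^\circ X_{\tau_1}/\mathbb E^\circ\tau_1$,*
$$\mathbb E^\circ\max_{t\le\tau_1}|X_t-vt|^{2+1/100}\le C.$$

For $\gamma=3$, part (b) does not give a second moment of $\tau_1$. Part (c) is what makes the central limit theorem available in three dimensions.

### 3.3. The steady state and speed of convergence

**Theorem 3.2.** *For every $F$ there is a stationary path law $\mathbb Q_F$ such that, for $0<q<\gamma-2$,*
$$\big\|\mathbb P\big((\eta_{t+r})_{r\ge0}\in\cdot\,\big)-\mathbb Q_F\big\|_{\rm TV}\le C(F,q)\,t^{-q}.$$

*Proof.* Let $n$ be an integer. Given that the last $\tau_k\le n$ equals $n-j$, the process after time $n$ has the law of $(\eta_{j+r})_{r\ge0}$ under $\mathbb P^\circ(\,\cdot\mid\tau_1>j)$. Let $\mathbb Q_F$ be the mixture of these laws with weights $\mathbb P^\circ(\tau_1>j)/\mathbb E^\circ\tau_1$.

Two independent renewal sequences with the same aperiodic increment law have a first common point with finite $q$th moment, provided that the delays have finite $q$th moments and the increments a finite moment of order $q\vee1$ [Lindvall (1992), Chapter II]. By Theorem 3.1(b), this applies to $(\tau_k)$ and its stationary version. The coupling inequality gives the bound for integer $t$.

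The unit of time is arbitrary, since changing it only changes $\kappa$, $\beta$ and $F$. So convergence also holds along the multiples of $1/k$, for every $k$. Thus $\mathbb Q_F$ is invariant under rational shifts, and by right-continuity under all shifts. The distance is then nonincreasing in $t$, which gives the bound for real $t$. ∎

The rate $t^{-(\gamma-1)}$ of the environment thus becomes $t^{-(\gamma-2)+\varepsilon}$ for the environment process.

### 3.4. Consequences for the body

**Theorem 3.3.** *For every $F$ we have $X_t/t\to v(F)$ almost surely, and there is $\sigma(F)\in(0,\infty)$ such that*
$$\Big(\frac{X_{tT}-v(F)tT}{\sqrt T}\Big)_{t\ge0}\Longrightarrow\sigma(F)W\qquad(T\to\infty)$$
*for the locally uniform topology, where $W$ is standard Brownian motion. The functions $v$ and $\sigma$ are continuous.*

*Proof.* The pairs $(\tau_k-\tau_{k-1},X_{\tau_k}-X_{\tau_{k-1}})$, $k\ge2$, are i.i.d. and integrable. The body travels at most $K(\tau_k-\tau_{k-1})$ during the $k$th block. This gives the law of large numbers, and $|v|\le K$. Put
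$$\sigma^2(F)=\mathbb E^\circ(X_{\tau_1}-v\tau_1)^2/\mathbb E^\circ\tau_1.$$
By Theorem 3.1, it is bounded away from 0 and $\infty$ on $[-F_0,F_0]$.

We prove a uniform form of the invariance principle. Let $|F_i|\le F_0$, $T_i\to\infty$ and $\sigma(F_i)\to\sigma_*$. Then, with force $F_i$,
$$T_i^{-1/2}\big(X_{tT_i}-v(F_i)tT_i\big)_{t\ge0}\Longrightarrow\sigma_*W.\tag{3.1}$$
Indeed, by (c) the centered block increments satisfy Lyapunov's condition, so Donsker's theorem for triangular arrays applies to their partial sums. By (b) the block lengths are uniformly integrable, so $\tau_n/n-\mathbb E^\circ\tau_1\to0$ in probability, uniformly in $F$. The contribution of the first block is tight by (a) and (b). By (c) and a union bound, the largest oscillation of $X_t-vt$ within one of the next $n$ blocks is $o(\sqrt n)$ in probability. A random time change now gives (3.1).

For continuity, let $F_i\to F$, and pass to a subsequence with $v(F_i)\to v_*$ and $\sigma(F_i)\to\sigma_*$. On a fixed time interval only finitely many particles come within distance 1 of the body, and the motion with force $F$ is regular. Hence $X_T$ with force $F_i$ converges almost surely to $X_T$ with force $F$. By (3.1), the Prokhorov distance between the law of $(X_T-v(F_i)T)/\sqrt T$ and $N(0,\sigma^2(F_i))$ tends to 0 as $T\to\infty$, uniformly in $i$. Letting $i\to\infty$, we get $(X_T-v_*T)/\sqrt T\Rightarrow N(0,\sigma_*^2)$ with force $F$. So $v_*=v(F)$ and $\sigma_*=\sigma(F)$. ∎

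To relate drift and variance we use the work symmetry of Bochkov and Kuzovlev (1977). Its proof for our infinite system is given at the end of Section 5.

**Lemma 3.4.** *For all $t>0$ and measurable $f\ge0$,*
$$\mathbb E f(X_t)=\mathbb E\big[f(-X_t)e^{-\beta FX_t}\big].$$

That such a symmetry contains linear response was observed by Gallavotti (1996). We use it on the time scale $F^{-2}$ of Lebowitz and Rost (1994).

**Theorem 3.5.** *We have $v(0)=0$, $Fv(F)>0$ for $F\ne0$, and*
$$\lim_{F\to0}\frac{v(F)}F=\frac\beta2\,\sigma^2(0).$$

*Proof.* By reflection $v$ is odd, so let $F>0$. Lemma 3.4 gives $\mathbb Ee^{-\beta FX_t}=1$, hence $\mathbb P(X_t\le-\sqrt t)\to0$. Since $\sigma(F)>0$, Theorem 3.3 forces $v(F)>0$.

Let $F_i\downarrow0$ and $T_i=(F_i^2+F_iv(F_i))^{-1}$, so that $T_i\to\infty$. Along a subsequence, $F_iv(F_i)T_i\to a\in[0,1]$ and $F_i^2T_i\to1-a$. By (3.1) and the continuity of $\sigma$,
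$$F_iX_{T_i}\Longrightarrow\nu:=N\big(a,(1-a)\sigma^2(0)\big).$$
Lemma 3.4, applied to continuous functions of compact support, gives $\nu(dy)=e^{\beta y}\nu(-dy)$. This excludes $a=1$. Comparing Gaussian densities then gives $2a=\beta(1-a)\sigma^2(0)$. Therefore $v(F_i)/F_i\to a/(1-a)=\beta\sigma^2(0)/2$. ∎

## 4. Example: The ideal gas in thermal equilibrium

Let $D\subset\mathbb R^{d-1}$ be a ball of radius $R$, and let the body be the disk $\{X_t\}\times D$. At time 0 the gas is a Poisson process of density $\lambda>0$ in $\mathbb R^d$, with independent velocities of density $\varphi^{\otimes d}$. Collisions are elastic, so the axial velocities obey (2.1) and the transverse velocities are unchanged.

By convexity, a particle is in $\mathbb R\times D$ during at most one time interval. Parametrize its transverse motion by the entrance time $s$, the entrance point $y\in\partial D$ and the transverse velocity $w$. If $n(y)$ is the inner normal, the intensity of these variables is
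$$\lambda\,ds\,(w\cdot n(y))^+\varphi^{\otimes(d-1)}(w)\,dS(y)\,dw,$$
and the lifetime is $\ell=2R\,(w\cdot n(y))/|w|^2$. Given these variables, the axial position at time $s$ and the axial velocity have intensity $dx\,\varphi(u)\,du$. We obtain the environment of Section 2.1.

The resulting measure $\kappa$ is finite and charges every interval. Since $\ell>t$ implies $|w|<2R/t$,
$$\kappa(t,\infty)\le C\int_{|w|<2R/t}|w|\,dw\le Ct^{-d}.$$

**Corollary 4.1.** *Theorems 3.2, 3.3 and 3.5 hold for the sliding disk in the ideal gas, with $\gamma=d$, for all $d\ge3$ and all $M,R,\lambda,\beta>0$.*

The planar Maxwellian gas has $\gamma=2$ and is not covered. The constraint to the axis is also essential to our argument, since it makes the lifetimes independent of the body.

## 5. Proofs

The plan is as follows. Conservation of energy shows that, at most times, the past trajectory lies in a backward cone of fixed slope. Everything the body has changed or learned about the living particles is then contained in a set of finite intensity. With positive probability this set empties, and newly born particles give the body a prescribed velocity distribution. If the attempt fails, we recenter and repeat it. This proves (a) and (b). A very long block is typically caused by one long-lived particle, and for (c) we show that the body keeps its drift in the presence of such a particle.

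Throughout, $|F|\le F_0$ and $a_0=F_0/M$. Constants $c,C$ may depend on $\kappa,\beta,M,F_0$ and on the exponents in use. We will need the Mecke formula [Last and Penrose (2018), Chapter 4],
$$\mathbb E\sum_{z\in\omega}h(z,\omega)=\int\mathbb E\,h(z,\omega\cup\{z\})\,\mu(dz),\qquad h\ge0.$$

With (c) in mind, we allow one additional deterministic particle, the *intruder*. It collides like the others but is not a point of $\omega$. We only consider intruders for which the motion is almost surely regular. Let $\Delta_t^*$ be the absolute change of its velocity up to time $t$.

The *incoming speed* of a particle is $|u|$ before its birth and 0 after its death. While it lives on the right (left) of the body, it is the negative (positive) part of its current velocity. Incoming speeds never increase. We write $U$ for the incoming speed of the intruder at time 0. Without an intruder, $U=\Delta^*=0$.

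A collision conserves energy and does not decrease the outgoing part of the particle's velocity. So it does not increase $MV^2+\sum(\text{incoming speed})^2$. An external impulse $j$ on the body increases the square root of this quantity by at most $|j|/\sqrt M$. Hence, if the points of $\omega$ that collide during $[t_0,t]$ have original velocities $u_1,\dots,u_k$, then
$$|V_t|\le|V_{t_0}|+\Big(\frac1M\sum_iu_i^2\Big)^{1/2}+a_0(t-t_0)+\frac{\Delta^*_t-\Delta^*_{t_0}}M.\tag{5.1}$$
Alternatively, the last term may be dropped if $U$ is included among the $u_i$.

For a constant $K$, to be fixed after Lemma 5.2, put
$$\mathcal C(t,y)=\big\{z:\ s\le t<s+\ell,\ |x_z(t)-y|\le(K+|u|)(t-s)\big\}.$$
By the triangle inequality,
$$\mathcal C(t',y')\cap\{z\text{ alive at }t\}\subset\mathcal C(t,y)\qquad\text{if }|y-y'|\le K(t-t').\tag{5.2}$$
For $T\ge1$, let $\mathcal B(T)$ be the union of the $\mathcal C(t,y)$ over $0\le t\le T$ and $|y|\le KT$. Its elements satisfy $-\ell<s\le T$ and $|x|\le KT+(K+2|u|)\ell$. Hence $\mu(\mathcal B(T))<\infty$, and for $1\le L\le T$,
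$$\int_{\mathcal B(T)\cap\{\ell>L\}}(1+u^2)^2\,d\mu\le C\int_{\ell>L}(T+\ell)^2\kappa(d\ell)\le CT^2L^{-\gamma}.\tag{5.3}$$

Set $\mathcal R_t=\bigcup_{0\le r\le t}\mathcal C(r,X_r)$. The points of $\omega\cap\mathcal R_t$ are *revealed* by time $t$. Every point of $\omega$ is revealed no later than its first collision. Let $\chi_1,\chi_2,\dots$ be independent uniform variables on $[0,1]$, and let $\mathcal F_t$ be generated by $V_0$, $\omega\cap\mathcal R_t$ and $(\chi_n)_{n\le t}$.

**Proposition 5.1 (Exploration).**

(a) *For every $V_0$ there is almost surely a unique regular motion for all times. The same holds with $\mu$-almost every intruder.*

(b) *Given $\mathcal F_t$, the unrevealed particles form a Poisson process of intensity $\mu$ on the complement of $\mathcal R_t$.*

(c) *At time $t>0$, particles with lifetime in $d\ell$ and velocity in $du$ are revealed at rate at most*
$$2(K+2|u|+|V_t|)\,\ell\,\kappa(d\ell)\,\varphi(u)\,du.$$

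*Proof.* Finitely many particles with prescribed life intervals form, with the body, a billiard in a constant force field. Its flow preserves Lebesgue measure and is regular for almost all initial data, by the usual argument [Cornfeld, Fomin and Sinai (1982), Chapter 6]. Namely, the map from one collision to the next preserves the flux measure on the collision surface in time-extended phase space. Multiple or grazing collisions, and collisions at prescribed times, have flux measure zero. The flux measure is finite on bounded sets, and the map increases the time coordinate, so Poincaré recurrence excludes accumulation. By Galilean invariance the conclusion holds for each fixed $(X_0,V_0)$. Thus, almost surely, every finite subset of $\omega$ defines a regular motion, also together with almost any intruder.

Start with the finitely many points in $\mathcal C(0,0)$. Run their motion until $\mathcal R_t$ meets a new point of $\omega$, add this point, and continue. At each stage $\mathcal R_t$ grows in a way determined by what is already revealed. Induction and the independence property of Poisson processes give (b), up to a possible explosion time.

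For fixed $(s,\ell,u)$, the $x$-section of $\mathcal C(t,X_t)$ is an interval. It is a single point at $t=s$, and its endpoints move with speed at most $K+2|u|+|V_t|$. Integrating over $s\in(t-\ell,t]$ gives (c).

Finally, let $H_t$ be the sum of $1+u^2$ over the revealed particles. By (5.1), $|V_t|\le C'(1+t+H_t)$, with $C'$ depending also on $V_0$ and $U$. By (c) and Gronwall's lemma, the expectation of $H_t$, stopped at the $k$th revelation, is bounded uniformly in $k$. So there is no explosion. Uniqueness holds because a bounded piece of trajectory meets the free trajectories of only finitely many living particles. ∎

The next lemma replaces the speed limit of a random walk. The union bound in its proof is the one used for greedy lattice animals [Cox et al. (1993)].

**Lemma 5.2.** *There are a constant $K_0$ and a random variable $\zeta=\zeta(\omega)\ge1$ with $\mathbb P(\zeta>T)\le Ce^{-T}$, neither depending on $K$, such that for all integers $T\ge\zeta+V_0^2+U^2$,*
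$$\sum_{n=0}^{T-1}\sup_{[n,n+1]}|V|\le K_0T,\qquad(\Delta_T^*)^2\le K_0T.$$

*Proof.* A *chain* is a sequence of closed intervals $I_0,\dots,I_{T-1}$ with integer endpoints and lengths $D_n\ge1$, such that $0\in I_0$ and consecutive intervals intersect. Put $S=\sum_nD_n\ge T$. Given $I_{n-1}$ and $D_n$, there are at most $(D_{n-1}+1)(D_n+1)$ choices of $I_n$. So, for every $\varepsilon>0$,
$$\sum_{\rm chains}e^{-\varepsilon S}\le\Big(\sum_{D\ge1}(D+1)^2e^{-\varepsilon D}\Big)^T.\tag{5.4}$$

Fix a chain. Let $Q$ be the sum of $1+u^2$ over the points of $\omega$ whose free trajectory, while alive, meets one of the boxes $[n,n+1]\times I_n$. For one box, the velocities of these particles have intensity at most $C(D_n+|u|)\varphi(u)\,du$. Hence $\mathbb Ee^{\beta Q/4}\le e^{CS}$.

Call a point of $\omega$ a *marker* for $n$ if $n-1<s\le n$, $\ell>2$, $|u|\le1$ and $x$ lies in the middle third of $I_n$. The index $n$ has no marker with probability $e^{-c_1D_n}$, where $c_1>0$, independently for different $n$. If $S'$ is the sum of $D_n$ over the indices without a marker, then $\mathbb Ee^{c_1S'}\le2^T$.

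By Markov's inequality and (5.4), there is a constant $C_1$ such that, with probability at least $1-2e^{-T}$,
$$Q\le C_1S\quad\text{and}\quad S'\le S/2+C_1T\qquad\text{for all chains}.\tag{5.5}$$
Let $\zeta$ be the least positive integer such that (5.5) holds for all $T\ge\zeta$.

Now take the chain $I_n=[\lfloor\min_{[n,n+1]}X\rfloor,\lfloor\max_{[n,n+1]}X\rfloor+1]$. Let $\Delta_i$ be the absolute velocity change of particle $i$ up to time $T$, and let $\Sigma=\sum_i\Delta_i^2$, the intruder included. A particle with initial incoming speed $U_i$ gains kinetic energy at least $\Delta_i^2/2-U_i\Delta_i\ge\Delta_i^2/4-U_i^2$. Every colliding point of $\omega$ is counted in $Q$. The energy balance therefore gives
$$\Sigma/4\le MV_0^2/2+F_0|X_T|+U^2+Q\le CS.\tag{5.6}$$

During $[n,n+1]$, a marker $i$ for $n$ is alive and stays within $2(1+\Delta_i)$ of its birthplace, by monotonicity of its velocity. The body cannot cross it, yet comes within distance 1 of both ends of $I_n$. Hence $D_n\le6\Delta_i+9$. Different indices have different markers, so (5.5), (5.6) and the Cauchy–Schwarz inequality give
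$$S\le CT+C\sqrt{T\Sigma}\le CT+C\sqrt{TS}.$$
Thus $S$, $Q$ and $\Sigma$ are all at most $CT$. This proves the second claim.

By monotonicity again, the total variation of $V$ on $[0,T]$ is at most
$$a_0T+M^{-1}\sum_i\Delta_i\le a_0T+M^{-1}\sqrt{(Q+1)\Sigma}\le CT.$$
Since $\sup_{[n,n+1]}|V|$ is at most $D_n$ plus the variation of $V$ on $[n,n+1]$, the first claim follows. ∎

In particular, for all $t\ge0$,
$$\int_0^t|V_r|\,dr+(\Delta_t^*)^2\le C(t+\zeta+V_0^2+U^2).\tag{5.7}$$

We now fix
$$b=2a_0+5,\qquad J=[0,1],\qquad J^\pm=J\pm b,\qquad K=\max(4K_0,\ b+a_0+2).$$
Under $\mathbb P^\circ$, the velocity $V_0$ is uniform on $J$ and, independently, $\omega$ is conditioned to have no point in $\mathcal C(0,0)$. This event has positive probability. So upper bounds proved for each fixed $V_0\in J$ hold under $\mathbb P^\circ$ up to a constant factor.

An integer time $n$ is *quiet* if no revealed particle is alive at time $n$. It is *clean* if it is quiet and
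$$Y_n:=\sup_{0\le t\le n}\int_t^n(|V_r|-K)\,dr=0.$$
At a clean time, (5.2) shows that the elements of $\mathcal R_n$ that have not yet died are exactly those of $\mathcal C(n,X_n)$. By Proposition 5.1(b), the particles not yet dead, seen from $(n,X_n)$, are then distributed as under $\mathbb P^\circ$, independently of $\mathcal F_n$. It remains to reset the velocity.

We say that the intruder *$(A,m)$-obstructs* at time $n$ if, continued freely, it would meet the cone
$$\{(t,x):n<t\le n+m,\ |x-X_n|\le A(t-n)\}$$
while alive. A *kick* occurs in $(n,n+1]$ if exactly one particle is revealed in this interval, and this particle is born in $(n,n+\frac13)$, dies in $(n+\frac23,n+1)$ and collides exactly once, at a time in $[n+\frac13,n+\frac23]$. A kick leads from a quiet time to a quiet time.

**Lemma 5.3.** *Let $n$ be quiet and $|V_n|\le A$, and suppose that the intruder does not $(A+a_0,1)$-obstruct. Let $J'\subset[-A,A]$ be a unit interval at distance at least $b-1$ from $V_n$. There is a unit interval $I=I(V_n,J')$ such that the measure*
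$$\mathbb P\big(\text{kick},\ (X_{n+1}-X_n,V_{n+1})\in\cdot\mid\mathcal F_n\big)$$
*has a density $\rho\ge p(A)>0$ on $I\times J'$. During such a kick $|V|\le A+a_0$. If $n$ is clean, $\rho$ depends on $\mathcal F_n$ only through $V_n$.*

*Proof.* Shift so that $n=0$ and $X_0=0$, and put $a=F/M$. Suppose that a particle of velocity $u$ hits the body at time $t\in[\frac13,\frac23]$. Its relative velocity is $w=u-V_0-at$, and $V$ jumps by $j=2w/(M+1)$. If there is no other collision, then
$$V_1=V_0+a+j,\qquad X_1=V_0+a/2+j(1-t).$$
If $V_1\in J'$, then $2|w|\ge|j|\ge a_0+4$. Another meeting with this particle would be at time distance $2|w|/|a|>1$, so there is none in $[0,1]$. Also $|V|\le A+a_0$, so the intruder is not met.

As $V_1$ ranges over $J'$, the jump has constant sign and $|j|$ ranges over some $[j_0,j_0+1]$ with $j_0\ge4$. For each such $j$, the values of $|j|(1-t)$ cover $[(j_0+1)/3,(j_0+4)/3]$. This defines $I$.

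Particles born after time 0 are unrevealed. Those with the required birth and death have intensity $c_0|w|\varphi(u)\,dt\,du$ in the variables $(t,u)$, where $c_0>0$ by Assumption 1. The map $(t,u)\mapsto(X_1,V_1)$ is injective with Jacobian $2|j|/(M+1)$. The Mecke formula gives
$$\rho=\tfrac14c_0(M+1)^2\,\varphi(u)\,e^{-\mu(\mathcal R_1\setminus\mathcal R_0)},$$
with $\mathcal R_1$ computed along the trajectory just described. Here $u$ is bounded in terms of $A$, and so is the exponent, by the computation for Proposition 5.1(c). At a clean time the relevant part of $\mathcal R_0$ is $\mathcal C(0,0)$, which gives the last assertion. ∎

We now use the splitting device of Nummelin (1978), with $p_0=p(b+1)$.

**Definition 5.4.** The time $n+1$ is a *regeneration time* if:

1. $n$ is clean and $V_n\in J^+\cup J^-$;
2. the intruder does not $(K,1)$-obstruct at time $n$;
3. a kick occurs in $(n,n+1]$, with $(X_{n+1}-X_n,V_{n+1})\in I(V_n,J)\times J$;
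4. $\chi_{n+1}\le p_0/\rho(X_{n+1}-X_n,V_{n+1})$.

These times are $\tau_1<\tau_2<\cdots$, and $\tau_0=0$. For $k\ge1$, let $\mathcal G_k^-$ be generated by the events $E\cap\{\tau_k=n+1\}$ with $E\in\mathcal F_n$, and let $\mathcal G_k=\mathcal G_k^-\vee\sigma(X_{\tau_k})$. We take $\mathcal G_0$ trivial.

*Proof of Theorem 3.1, part (a).* We work on $\{\tau_k<\infty\}$; finiteness will follow from part (b). By Lemma 5.3 and condition 4, given $\mathcal G_k^-$,
$$X_{\tau_k}\text{ is uniform on a unit interval, and }V_{\tau_k}\text{ is independent of it and uniform on }J.\tag{5.8}$$
The speed in the last step is at most $K$, so $\tau_k$ is clean. Hence the data seen from $(\tau_k,X_{\tau_k})$ have law $\mathbb P^\circ$ and are independent of $\mathcal G_k$. Since $\tau_k$ is quiet and $Y_{\tau_k}=0$, the later regeneration times are those of the restarted system.

The bound on the path length is $Y_{\tau_1}=0$, and the variance bound follows from (5.8). Under $\mathbb P^\circ$, successive kicks into $J^+,J$ or into $J^+,J^-,J$ show that $\tau_1=2$ and $\tau_1=3$ both have positive probability. ∎

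This argument also applies with an intruder. By condition 2, the intruder is not touched in the last step. Its state in the restarted system is therefore $\mathcal G_k$-measurable, and its incoming speed is at most $U$.

Say that the intruder is *disturbed* in a time interval if it is born or dies there, or if $\Delta^*$ increases there by at least 1.

**Lemma 5.5.** *For all $A,m\ge1$ there is $p>0$ with the following property. If $n$ is quiet, $|V_n|\le A$ and the intruder $(A,m)$-obstructs at time $n$, then, given $\mathcal F_n$, it is disturbed in $(n,n+m+1]$ with probability at least $p$.*

*Proof.* Shift so that $n=0$ and $X_0=0$. We may assume that the intruder is alive throughout $[0,m+1]$ and on the right. Since it obstructs, its velocity is at most $A$, and its free position at time $m+1$ is at most $A(m+1)$. If it is undisturbed, its true position then is at most $(A+1)(m+1)$.

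Put $A_1=A+a_0+1/M$. For a large constant $w$, let $\mathcal A$ be the set of particles with
$$0<s<1,\qquad m+1<\ell<m+2,\qquad -A_1-1<x<-A_1,\qquad w<u<w+1.$$
As long as the intruder is undisturbed and no point of $\omega$ collides except one from $\mathcal A$, (5.1) bounds the speed by a constant. During this time the newly explored set stays in $\mathcal B(T')$, for a constant $T'$. With conditional probability at least $\mu(\mathcal A)e^{-\mu(\mathcal A\cup\mathcal B(T'))}>0$, there is exactly one unrevealed point in $\mathcal A\cup\mathcal B(T')$, and it lies in $\mathcal A$.

Suppose that this happens and the intruder is undisturbed. Then no other particle takes part, and the new particle is born on the left of the body. From its birth on, the total momentum of this particle and the body is at least $w-MA-F_0(m+1)-1$. For $w$ large, their center of mass at time $m+1$ exceeds $(A+1)(m+1)$. This is impossible, since both are on the left of the intruder. ∎

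For an integer $B\ge1$, call $n\ge1$ *good* if $Y_n=0$, $|V_n|\le K$, and at most $B$ revealed particles are alive at time $n$, all with $\ell\le B$ and $|u|\le B$.

**Lemma 5.6.** *For every $B$ there are $m\in\mathbb N$ and $p>0$ such that, if $n$ is good, then with conditional probability at least $p$ the interval $(n,n+m]$ contains a regeneration time or the intruder is disturbed in it.*

*Proof.* As long as no new particle is revealed and the intruder is undisturbed, (5.1) bounds the speed on $[n,n+B]$ by a constant $A\ge K$. By Proposition 5.1(c), with probability bounded below, nothing is revealed until time $n'=n+B$ or an earlier disturbance. If there is no disturbance, then $n'$ is quiet, $|V_{n'}|\le A$ and $Y_{n'}\le AB$.

Put $A'=A+a_0$ and $m'=\lceil AB+A'\rceil+2$. If the intruder $(A',m')$-obstructs at time $n'$, apply Lemma 5.5.

Otherwise apply Lemma 5.3 $m'-1$ times. The first kick goes into whichever of $J^\pm$ is farther from $V_{n'}$, and the following ones alternate between $J^+$ and $J^-$. All speeds are at most $A'$, so the intruder never obstructs. The first step increases $Y$ by at most $A'$. In each later step $|V|\le b+1+a_0\le K-1$, so $Y_{k+1}\le(Y_k-1)^+$. Thus $n'+m'-1$ satisfies conditions 1 and 2 of Definition 5.4, and $n'+m'$ is a regeneration time with conditional probability $p_0$. ∎

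**Lemma 5.7.** *For fixed $V_0$, integers $T\ge2(V_0^2+U^2)$ and $1\le L\le T$,*
$$\mathbb P\big(\tau_1>T,\ \text{no particle with }\ell>L\text{ is revealed by time }T\big)\le Ce^{-cT/L}.$$

*Proof.* We may assume $\zeta\le T/2$, so that Lemma 5.2 applies. Put $W_j=\sup_{[j,j+1]}|V|$. By the one-sided maximal inequality, at most $K^{-1}\sum_{j<T}W_j\le T/4$ times $n\in\{1,\dots,T\}$ satisfy $\sum_{j=k}^{n-1}W_j>K(n-k)$ for some $k<n$. At all other times $Y_n=0$ and $|V_n|\le K$.

The number of times $n\le T$ at which the condition on the living particles fails is at most the sum, over the revealed particles, of
$$g(\ell,u)=(\ell+1)\big(B^{-1}+\mathbf 1_{\ell\vee|u|>B}\big).$$
Since $\int\ell^2\kappa(d\ell)<\infty$, we can fix $B$ so that
$$\iint4(K+|u|)\,\ell\,g(\ell,u)\,\kappa(d\ell)\varphi(u)\,du\le\tfrac1{16}.$$
Let $f=g\mathbf 1_{\ell\le L}/(4L)$. Then $0\le f\le1$, so $e^f-1\le2f$. By Proposition 5.1,
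$$\exp\Big(\sum_{z\in\omega\cap\mathcal R_t}f(z)-2\int_{\mathcal R_t}f\,d\mu\Big)$$
is a supermartingale with mean at most 1. On $\{\zeta\le T/2\}$ we have $\int_{\mathcal R_T}f\,d\mu\le\mu(\mathcal C(0,0))+T/(64L)$. So, outside an event of probability $Ce^{-T/(32L)}$, the sum of $g\mathbf 1_{\ell\le L}$ over the revealed particles is at most $T/4$. On the event in the lemma there are then at least $T/2$ good times up to $T$.

Start a trial of duration $m$ at the first good time, another at the first good time at least $m$ later, and so on. At least $T/(2m)-1$ trials are completed by time $T$. Each succeeds, in the sense of Lemma 5.6, with conditional probability at least $p$. By comparison with a binomial variable, at least $cT$ of them succeed, outside an event of probability $Ce^{-cT}$. At most $2+\Delta_T^*\le2+\sqrt{K_0T}$ successes are disturbances. For large $T$, one of them is therefore a regeneration. ∎

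*Proof of Theorem 3.1, part (b).* We first work under $\mathbb P^\circ$ and allow an intruder. Fix a small $\varepsilon>0$, and put $L=T^{1-\varepsilon}$ and $h(T)=1+U^2+\mathbb E^\circ(\tau_1\wedge T)$. No particle is revealed at time 0. By Proposition 5.1(c) and (5.7), the probability that a particle with $\ell>L$ is revealed by time $\tau_1\wedge T$ is at most $CL^{1-\gamma}h(T)$. So Lemma 5.7 gives, for integers $T\ge2(1+U^2)$,
$$h(T+1)-h(T)=\mathbb P^\circ(\tau_1>T)\le CT^{-(\gamma-1)(1-\varepsilon)}h(T).$$
The factors in front of $h(T)$ are summable. Hence $\sup h\le C(1+U^2)$. Inserting this in the same inequality, we obtain
$$\mathbb E^\circ\tau_1^{\,r}\le C_r(1+U^2)^r,\qquad1\le r<\gamma-1.\tag{5.9}$$

Under $\mathbb P$, without an intruder, we have $\mathcal R_T\subset\mathcal B(T)$ unless $\zeta\vee V_0^2>T/2$. Lemma 5.7 and (5.3) give
$$\mathbb P(\tau_1>T)\le Ce^{-cT^\varepsilon}+CT^{2-\gamma(1-\varepsilon)},$$
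which is the remaining claim. ∎

From now on $v$ is the velocity of the system without an intruder. The next lemma rests on two facts. An intruder can take part in few violent collisions, because each of them pushes its velocity in the same direction. Gentle collisions are unlikely, by (5.8).

**Lemma 5.8.** *With an intruder of initial velocity $u$, for all integers $n\ge1$,*
$$\mathbb E^\circ\max_{t\le n}|X_t-vt|\le C(1+u^2)^2\,n^{11/12}.$$

*Proof.* Put $\Lambda=1+u^2$ and $\xi_k=X_{\tau_k}-X_{\tau_{k-1}}-v(\tau_k-\tau_{k-1})$. Applying (5.9) conditionally on $\mathcal G_{k-1}$, and then (5.7), we get
$$\|\tau_k-\tau_{k-1}\|_{3/2}+\|\xi_k\|_{3/2}\le C\Lambda,\qquad\mathbb E^\circ\Delta^*_{\tau_n+1}\le C\sqrt{\Lambda n}.\tag{5.10}$$

Restart the system at $(\tau_{k-1},X_{\tau_{k-1}})$ with the same data, but with the intruder deleted. Let $\tilde X^k$ be the resulting trajectory and $\tilde\tau_k$ its first regeneration time, and put $\tilde\xi_k=\tilde X^k_{\tilde\tau_k}-v\tilde\tau_k$. These are independent of $\mathcal G_{k-1}$, and $\tilde\xi_k$ has mean zero. The two systems agree until the intruder is hit. Hence $\xi_k=\tilde\xi_k$ unless one of the following happens:

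- (i) the intruder is hit within time $\tilde\tau_k$, and the first such collision has relative speed greater than $\theta:=n^{-1/4}$;
- (ii) the intruder is hit within time $\tilde\tau_k$, and the first such collision has relative speed at most $\theta$;
- (iii) it is not hit, but it $(K,1)$-obstructs at the clean time $\tau_{k-1}+\tilde\tau_k-1$.

In each case, the collision or obstruction occurs within the $k$th block of the true system. Let $E_k$ be the union of the three events.

In case (i), $\Delta^*$ increases by at least $c\theta$. By (5.10), the expected number of such $k\le n$ is at most $C\sqrt{\Lambda n}/\theta$.

For case (ii), let $k\ge2$ and condition on $\mathcal G^-_{k-1}$ and $(\tilde X^k,\tilde\tau_k)$. In the restarted frame, the free continuation of the intruder is $y+u't$. Here $u'$ is fixed and, by (5.8), $y$ is uniform on a unit interval. The function $\psi(t)=\tilde X^k_t-u't$ is continuous and piecewise smooth, and (ii) requires
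$$y\in\psi\big(\{t\le\tilde\tau_k:|\psi'(t-)|\le\theta\}\big).$$
This set has Lebesgue measure at most $\theta\tilde\tau_k$. So (ii) has probability at most $C\theta$.

For case (iii), let $N$ be the number of quiet times $j<\tau_n$ with $|V_j|\le K$ at which the intruder $(K,1)$-obstructs. By Lemma 5.5, each is followed by a disturbance in $(j,j+2]$ with conditional probability at least $p$. Hence
$$p\,\mathbb E^\circ N\le2\,\mathbb E^\circ(2+\Delta^*_{\tau_n+1})\le C\sqrt{\Lambda n}.$$

Altogether, $\sum_{k\le n}\mathbb P^\circ(E_k)\le C\Lambda n^{3/4}$. By Hölder's inequality,
$$\sum_{k\le n}\mathbb E^\circ\big|\mathbb E^\circ[\xi_k\mid\mathcal G_{k-1}]\big|\le\sum_{k\le n}\mathbb E^\circ\big[|\xi_k-\tilde\xi_k|\mathbf 1_{E_k}\big]\le C\Lambda n^{2/3}(\Lambda n^{3/4})^{1/3}.$$
The variables $\xi_k-\mathbb E^\circ[\xi_k\mid\mathcal G_{k-1}]$ are martingale differences. For martingale differences $d_k$ and $1<r\le2$, Burkholder's inequality gives
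$$\mathbb E\max_{j\le n}\Big|\sum_{k\le j}d_k\Big|^r\le C_r\sum_{k\le n}\mathbb E|d_k|^r.\tag{5.11}$$
With $r=3/2$, their partial sums contribute at most $C\Lambda n^{2/3}$. The oscillation of $X_t-vt$ within block $k$ is at most $2K(\tau_k-\tau_{k-1})$, and by (5.10) its maximum over $k\le n$ also has mean at most $C\Lambda n^{2/3}$. Since $\tau_n\ge n$, the lemma follows. ∎

*Proof of Theorem 3.1, part (c).* We work under $\mathbb P^\circ$ without an intruder. Let
$$\xi_k^*=\max_{\tau_{k-1}\le t\le\tau_k}|X_t-X_{\tau_{k-1}}-v(t-\tau_{k-1})|\le2K(\tau_k-\tau_{k-1}).$$
For large $n$ put
$$\varepsilon=\tfrac1{100},\qquad y=n^{1-\varepsilon},\qquad L=n^{1-2\varepsilon},\qquad T=\lceil2n\,\mathbb E^\circ\tau_1\rceil.$$
By (5.9) and (5.11) with $r=2-\varepsilon$, we have $\mathbb P^\circ(\tau_n>T)\le Cn^{-1+\varepsilon}$. By Lemma 5.7, outside an event of probability $Cne^{-cn^\varepsilon}$, each block $k\le n$ with $\xi_k^*>y$ reveals a particle with $\ell>L$.

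Outside these two exceptional events we have $\mathcal R_{\tau_n}\subset\mathcal B(T)$, since $\tau_n$ is clean. There, $\max_{k\le n}\xi_k^*>y$ implies that $\omega$ has a point in $\mathcal B(T)\cap\{\ell>L\}$ and that $\max_{t\le T}|X_t-vt|>y/2$.

The motion in the environment $\omega\cup\{z\}$ is the motion with intruder $z$. So the Mecke formula, Lemma 5.8 and (5.3) bound the probability of this last event by
$$\frac{CT^{11/12}}y\int_{\mathcal B(T)\cap\{\ell>L\}}(1+u^2)^2\,d\mu\le\frac{CT^{11/12}\,T^2}{yL^3}\le Cn^{-1-1/12+7\varepsilon}\le Cn^{-1}.$$
Therefore $\mathbb P^\circ(\max_{k\le n}\xi_k^*>y)\le Cn^{-1+\varepsilon}$.

The variable $\xi_k^*$ is $\mathcal G_{k+1}$-measurable, so $\xi_1^*,\xi_3^*,\xi_5^*,\dots$ are i.i.d. It follows that
$$\mathbb P^\circ(\xi_1^*>n^{1-\varepsilon})\le Cn^{-2+\varepsilon}.$$
Since $(2-\varepsilon)/(1-\varepsilon)>2+\varepsilon$, this proves (c). ∎

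*Proof of Lemma 3.4.* It suffices to treat bounded $f$ of compact support. Replace the axis by a circle of length $N$, and keep the finitely many particles whose life meets $[0,t]$ and for which $|x_z(0)|<N/2$. Let $X_t$ denote the total displacement of the body. By rotation invariance, we may take its initial position uniform.

Given the list $\mathbf I$ of life intervals, the positions and velocities $\Gamma$ at time 0 have density proportional to $e^{-\beta H(\Gamma)}$, where $H$ is the total kinetic energy. Let particles move freely before birth and after death. Let $\Gamma'$ be the state at time $t$ with all velocities reversed. The map $\Gamma\mapsto\Gamma'$ is a Lebesgue measure preserving bijection up to null sets, and
$$H(\Gamma')=H(\Gamma)+FX_t.$$
Let $\mathbf I'$ be the list reflected by $r\mapsto t-r$. The motion started from $\Gamma'$ with life intervals $\mathbf I'$ retraces the original one, so its displacement is $-X_t$. Changing variables gives
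$$\mathbb E_{\mathbf I'}f(X_t)=\mathbb E_{\mathbf I}\big[f(-X_t)e^{-\beta FX_t}\big].$$
Since $\mathbf I'$ and $\mathbf I$ have the same law, the identity holds on the circle.

On the line, the motion up to time $t$ involves finitely many particles and bounded speeds. The expected number of retained particles with $|u|>N/(4t)$ tends to 0 as $N\to\infty$. Hence, with probability tending to 1, no particle reaches the body by going around the circle, and the motions on the circle and on the line coincide up to time $t$. Both integrands are bounded, so the identity passes to the limit. ∎
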